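\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bV}{\mathbb V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\mO}{\mathcal O}
\newcommand{\mD}{\mathcal D}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
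\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fl}{Fl}

\title{Hodge--Tate weights and the Tate locus of a $p$-adic local system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a geometric Zilber--Pink theorem for geometrically semisimple $p$-adic \'etale local systems, without assuming that they come from geometry. When the adjoint local system has level at least three, as measured by its Hodge--Tate weights, we show that the positive-dimensional part of the Tate locus is a finite union of algebraic subvarieties. These also contain the rigid analytic families along which the local Galois representations acquire a smaller reductive structure group. We give applications to the isolated points of the Tate locus and to hypersurfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

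We first state two consequences of our results. Let $X$ be a smooth, geometrically connected, quasi-projective variety over a number field or a finite extension of $\bQ_p$. Let $G$ be a connected adjoint semisimple group over $\bQ_p$, and let
\[
\rho:\pi_1(X)\to G(\bQ_p)
\]
be a continuous homomorphism under which the geometric fundamental group has Zariski dense image. Any geometrically semisimple $\bQ_p$-local system yields such a $\rho$ on a finite \'etale cover: take for $G$ the adjoint group of its connected geometric monodromy group.

We view the Lie algebra $\fg$ of $G$ as a local system on $X$. By a theorem of Petrov, it is de Rham at every place above $p$. We say that $\rho$ has \emph{level at least three} at such a place if every simple ideal of $\fg$ has a Hodge--Tate weight of absolute value at least $3$.

A \emph{subvariety} will mean an irreducible closed subvariety over the algebraic closure of the base field. For a subvariety $Z$, let $H_Z\subset G$ be the identity component of the Zariski closure of the geometric monodromy of the smooth locus $Z^{\sm}$. We call $Z$ \emph{special} if $H_Z\ne G$ and $H_Z$ has nontrivial image in every simple factor of $G$. The Galois representations at the smooth points of a special subvariety normalize $H_Z$, and so are not Zariski dense in $G$. In this sense the special subvarieties form the positive-dimensional part of the Tate (or degeneration) locus of $\rho$.

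\begin{thm}\label{T: global}
Let $X$ be defined over a number field, and suppose that $\rho$ has level at least three at one place above $p$. Then the union of all special subvarieties is a proper Zariski closed subset of $X$. It is the union of finitely many special subvarieties.
\end{thm}

\begin{rmk}
The Tate locus is the \'etale counterpart of the Hodge locus, and Cadoret \cite{Ca} has formulated conjectures on its sparsity for general $p$-adic local systems. The analogue of Theorem \ref{T: global} for integral variations of Hodge structure is due to Baldi--Klingler--Ullmo \cite{BKU}; see \cite{BU,Kh} for mixed variations. It applies to the cohomology of an algebraic family, where Kreutz \cite{Kr} compared the two loci. A general $\rho$ is not known to underlie a variation of Hodge structure, and even when it does, its Hodge numbers are not known to agree with its Hodge--Tate weights (cf. \cite[Conjecture 1.4]{DLLZ}). We need neither statement. According to \cite{BL}, Klingler has announced results on the rigid part of the monodromy locus of arbitrary complex local systems.
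\end{rmk}

Our results have content for algebraic families too, because they cover classes that exist only over a $p$-adic analytic base. Let $U_{n,d}$ be the space of smooth hypersurfaces of degree $d$ in $\mathbb P^{n+1}$.

\begin{thm}\label{T: hyp}
Let $n\ge3$ and $d\ge n+2$. There is a proper closed subset $\Sigma\subset U_{n,d}$, defined over $\bQ$, with the following property for all $p$. Let $S$ be a smooth connected rigid space over a finite extension of $\bQ_p$, and let $f:S\to U_{n,d}^{\an}$ be a family of hypersurfaces with non-constant moduli. If its primitive $\bQ_p$-cohomology is an orthogonal direct sum of two nonzero local systems on $S$, then $f(S)\subset\Sigma$.
\end{thm}

We come to the main theorems. From now on $X$ is defined over a finite extension $K$ of $\bQ_p$. Let $S$ be a smooth connected rigid space over a finite extension of $K$. A morphism $S\to X^{\an}$ is \emph{exceptional} if $\rho$ maps an open subgroup of $\pi_1(S)$ into a proper connected reductive subgroup of $G$. This applies in particular to classical points.

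For a classical point $x$, the stalk $\fg_x$ becomes semistable over a finite extension, and a power of Frobenius is a linear automorphism of the Lie algebra $D_{\st}(\fg_x)$. We call $x$ \emph{Frobenius generic} if the algebraic group generated by this automorphism has as identity component a maximal torus of $\Aut D_{\st}(\fg_x)$.

\begin{thm}\label{T: main}
Suppose that $\rho$ has level at least three.
\begin{enumerate}
\item[(i)] There are only finitely many maximal special subvarieties.
\item[(ii)] Let $S\to X^{\an}$ be exceptional, with $S$ geometrically connected, and let $Z$ be the Zariski closure of its image. Then $H_Z\neq G$.
\item[(iii)] Let $x$ be a Frobenius generic point that lies on no positive-dimensional subvariety $Z$ with $H_Z\ne G$. Then some neighborhood of $x$ in $X^{\an}$ contains no exceptional classical point, of any degree, other than possibly $x$.
\end{enumerate}
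\end{thm}

If $G$ is simple and every curve in $X$ has infinite geometric monodromy, then by (i) the second hypothesis in (iii) holds on a dense Zariski open set.

\begin{rmk}
Part (ii) is a substitute for the algebraicity of Hodge loci, which has no $p$-adic analogue in general. The bound on the level cannot be lowered in (i) or in Theorem \ref{T: global}. Indeed, surfaces of degree at least $5$ in $\mathbb P^3$ have level two, and their Noether--Lefschetz locus is dense. On the other hand, (iii) is only a local statement. We do not prove that the isolated points of the Tate locus are finite in number over a number field.
\end{rmk}

There is also a result in every level. For a subvariety $Z$, the Lie algebra $\fh_Z$ of $H_Z$ is a sub-local system of $\fg|_{Z^{\sm}}$. Let $\delta(Z)$ be the number of its negative Hodge--Tate weights, counted with multiplicity, and put
\[
\df(Z)=\delta(Z)-\dim Z.
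\]
Following the terminology of Habegger--Pila \cite{HP}, we call $Z$ \emph{optimal} if $\df(Z')>\df(Z)$ for every subvariety $Z'\supsetneq Z$.

\begin{thm}[Geometric Zilber--Pink]\label{T: ZP}
For any $\rho$, the optimal subvarieties have bounded degree with respect to a given projective embedding of $X$. In particular they lie in finitely many algebraic families.
\end{thm}

\begin{rmk}
Howe--Klevdal \cite{HK} study unlikely intersections for basic admissible pairs, by local methods. Theorems \ref{T: main}(i), (ii) and \ref{T: ZP} impose no condition on Newton polygons or on reduction, but they use that $X$ is algebraic.
\end{rmk}

The proofs start from the $p$-adic Riemann--Hilbert functor \cite{LZ,DLLZ}, which turns $\fg$ into a filtered algebraic connection. After an identification $\bar K\simeq\bC$, this connection has a holomorphic period map. It has no known lattice, real structure or polarization, and its monodromy representation is not known to be $\rho$. We show that its algebraic monodromy group is nevertheless the expected one. The Ax--Schanuel theorem for connections \cite{BCFN} then gives a lower bound for periods in terms of \'etale monodromy.

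Several steps have precedents. The use of complex functional transcendence for $p$-adic periods goes back to Lawrence--Venkatesh \cite{LV}. Uniform statements are deduced from Ax--Schanuel by differential algebra in \cite{PS,BU}. The strategy in level three is that of \cite{BKU}, and the study of jumping loci on $p$-adic balls appears in \cite{MP}.

Section \ref{S: period} treats the period map, and Section \ref{S: ZP} proves Theorem \ref{T: ZP}. The other three theorems are proved in Section \ref{S: app}.

\medskip

\noindent\textbf{Notations and conventions.}
We fix a field isomorphism $\bar K\simeq\bC$ and identify the two fields. Thus every complex subvariety of $X$ is defined over a finite extension of $K$. We enlarge $K$ whenever convenient. The \emph{weights} of a de Rham local system are the jumps of its Hodge filtration. The weights of any ideal of $\fg$ are symmetric about $0$, by the Killing form. Simple ideals and simple factors are taken over $\bQ_p$. A \emph{formal germ} is a morphism from $\Spf\bC[[z_1,\dots,z_e]]$. A point is \emph{very general} if it lies outside a suitable countable union of proper subvarieties.

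\section{The period map of a $p$-adic local system}\label{S: period}

\subsection{Statement of the theorem}
We use the following results.

\begin{enumerate}
\item[(R1)] \cite[Theorem 3.9]{LZ}. A local system on a smooth connected rigid space over $K$ is de Rham as soon as one classical stalk is. There is a tensor functor $D$ from de Rham local systems to filtered vector bundles with a Griffiths transverse integrable connection. It commutes with pullback, and on a point it is Fontaine's functor. In particular subquotients of de Rham local systems are de Rham, and $D$ and $\gr D$ are exact.
\item[(R2)] \cite[Theorem 1.1 and \S4.1]{DLLZ}. On a smooth algebraic variety $Y$, the filtered connection $D(\bV)$ is functorially algebraic, with regular singularities. Moreover,
\[
\dim_{\bQ_p}H^0(Y_{\bar K},\bV)=\dim_K H^0(Y,D(\bV))^{\nabla=0}.
\]
\item[(R3)] \cite[Theorem 1]{Pe}. A geometrically irreducible $\overline{\bQ}_p$-local system on a smooth variety over $K$ is de Rham after a twist by a Galois character.
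\item[(R4)] \cite[\S25]{Mo}. The pullback of a semisimple complex local system under a morphism of smooth quasi-projective varieties is semisimple.
\end{enumerate}

Let $\fg'$ be a simple ideal of $\fg\otimes\overline{\bQ}_p$. By (R3), $\End(\fg')$ is de Rham, and so is $\fg'\subset\End(\fg')$. Hence $\fg$ is de Rham.

By (R4), every $H_Z$ is reductive. The arithmetic monodromy of $Z^{\sm}$ normalizes $H_Z$, and so acts on its central torus through a finite group. Therefore
\begin{equation}\label{E: center}
\text{the center of $\fh_Z$ has only the weight $0$.}
\end{equation}

Put $\mD=D(\fg)_{\bC}$. This is a flat bundle of semisimple Lie algebras, with a filtration $F$ compatible with the bracket. For $x\in X(\bC)$, let $\Fl_x$ be the variety of filtrations of $\mD_x$ of the same type as $F_x$. Parallel transport to $x$ defines a holomorphic germ
\[
\Phi_x:(X(\bC),x)\to\Fl_x .
\]
Its Taylor series is obtained by solving the connection formally. It is therefore also the Taylor series of the $p$-adic analytic map defined in the same way.

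For $z\in Z^{\sm}(\bC)$, let $H_{Z,z}\subset\Aut(\mD_z)$ be the connected semisimple subgroup with Lie algebra $D([\fh_Z,\fh_Z])_z$.

\begin{thm}\label{T: period}
Let $Z$ be a subvariety of $X$ and $z\in Z^{\sm}(\bC)$.
\begin{enumerate}
\item[(i)] The map $\Phi_z$ sends the germ of $Z$ into the orbit $H_{Z,z}F_z$, which has dimension $\delta(Z)$.
\item[(ii)] If $H_Z$ is semisimple, then $H_{Z,z}$ is the identity component of the Zariski closure of the monodromy of $\mD$ on $Z^{\sm}(\bC)$.
\item[(iii)] Suppose that $H_Z$ is semisimple. Let $\Lambda$ be an irreducible complex analytic germ at a point $x$, with Zariski closure $Z$. If $\Phi_x(\Lambda)$ lies in an algebraic subset of $\Fl_x$ of dimension $s$, then
\[
\df(Z)\le s-\dim\Lambda .
\]
\end{enumerate}
\end{thm}

\subsection{Preliminaries}
Let $S$ be a smooth geometrically connected rigid space or algebraic variety over $K$, with a morphism to $X$. Let $A\subset G$ be a closed subgroup containing the image of $\pi_1(S)$. Every representation $W$ of $A$ is a subquotient of a sum of tensor constructions on $\fg$. It therefore defines a de Rham local system on $S$, again denoted by $W$.

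For $s\in S(\bar K)$ we obtain two fiber functors on $\Rep(A)$,
\[
\omega_s(W)=D(W)_s,\qquad \gr\omega_s(W)=\gr D(W)_s .
\]
Over $\bC$ both are isomorphic to the forgetful functor. In particular, the tensor derivations of either functor are the elements of its value on $\operatorname{Lie}A$.

\begin{lem}\label{L: orbit}
Let $N$ be a connected reductive normal subgroup of $A$, with Lie algebra $\fn$. Assume that the representations of $A/N$ define local systems pulled back from $\Spec K$. Put $\fh=[\fn,\fn]$. Let $x$ be the image of $s$, and let $H\subset\Aut(\mD_x)$ be the connected subgroup with Lie algebra $D(\fh)_s$. Then $\Phi_x$ sends the formal germ of $S$ at $s$ into $HF_x$.
\end{lem}

\begin{proof}
Let $v$ be a tangent vector at any point $s'\in S(\bar K)$. The graded connection gives endomorphisms $\theta_W(v)$ of $\gr\omega_{s'}(W)$ of degree $-1$. They are natural in $W$ and satisfy the Leibniz rule for tensor products. Hence they come from an element $\theta(v)\in\gr^{-1}\omega_{s'}(\operatorname{Lie}A)$.

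For a faithful representation $W$ of $A/N$, the filtered connection $D(W)$ is constant, so $\theta_W(v)=0$. Thus $\theta(v)\in\gr^{-1}D(\fn)_{s'}$. The group $A$ acts on the center of $\fn$ through a finite quotient, so this center has only the weight $0$. We conclude that $\theta$ takes values in the bundle $\gr^{-1}D(\fh)$.

Now trivialize $\mD$ by horizontal sections on the formal germ at $s$. The subbundle $D(\fh)$ becomes constant. Let $\gamma(z)$ be a formal arc in $S$ centered at $s$. By Griffiths transversality and the preceding paragraph, the derivative of $\Phi_x(\gamma(z))$ is given by the action of some $\xi(z)\in D(\fh)_s[[z]]$. Solve $g'g^{-1}=\xi$, $g(0)=1$ in $H(\bC[[z]])$. Then $g(z)^{-1}\Phi_x(\gamma(z))$ is constant, so the arc is sent into $HF_x$. A power series that vanishes on all arcs is zero, and the lemma follows.
\end{proof}

We record an elementary fact for repeated use. If a formal germ factors through a complex analytic germ, then it factors through one of its irreducible components, because $\bC[[z_1,\dots,z_e]]$ is a domain. If the formal germ is an immersion, this component has dimension at least $e$.

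Finally, we need the Ax--Schanuel theorem of Bl\'azquez-Sanz--Casale--Freitag--Nagloo.

\begin{enumerate}
\item[(R5)] \cite[Theorem A]{BCFN}. Let $H$ be a connected semisimple complex group. Let $P\to Y$ be a principal $H$-bundle with a flat algebraic connection whose differential Galois group is $H$. Let $V\subset P$ be an irreducible algebraic subvariety, and let $\mathcal V$ be an irreducible analytic subset of the intersection of $V$ with a horizontal leaf. If $\dim V<\dim\mathcal V+\dim H$, then the projection of $\mathcal V$ lies in a subvariety of $Y$ over which the Galois group is smaller than $H$. In particular this projection is not Zariski dense.
\end{enumerate}

\subsection{Proof of Theorem \ref{T: period}}
Choose a connected finite \'etale cover $Y\to Z^{\sm}$ whose geometric monodromy has Zariski closure $H_Z$, and a point $y$ above $z$. Let $A$ be the Zariski closure of the arithmetic monodromy of $Y$.

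Lemma \ref{L: orbit} with $N=H_Z$ gives the first assertion of (i). Morphisms of de Rham representations are strict. So the stabilizer of $F_z$ in $\operatorname{Lie}H_{Z,z}$ is the $F^0$ of this Lie algebra, and the dimension of the orbit is $\delta(Z)$ by \eqref{E: center}.

\medskip

We prove (ii). Let $A'=\Aut^\otimes(\omega_y)$ and $H'=H_{Z,z}$. An isomorphism of $\omega_y$ with the forgetful functor identifies $(A',H')$ with $(A,H_Z)_\bC$. Thus $H'$ is the subgroup acting trivially on the representations of $A/H_Z$.

Let $\Delta\subset A'$ be the Zariski closure of the monodromy of the connections $D(W)$. These connections are trivial for $W\in\Rep(A/H_Z)$, so $\Delta\subset H'$. By Chevalley's theorem, $\Delta$ is the stabilizer in $A'$ of a line in some $\omega_y(W)$. This line spans a flat line bundle $L\subset D(W)$ on $Y(\bC)$. Put $W_0=W^{H_Z}$. It suffices to show that
\begin{equation}\label{E: line}
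L\subset D(W_0),
\end{equation}
for then $H'$ fixes the line and $\Delta=H'$. We do this by passing to a variety on which $L$ becomes trivial while the \'etale monodromy stays large.

We may assume $\dim Y>0$. By the Lefschetz theorem there is a smooth connected curve $C\to Y$ inducing a surjection on topological fundamental groups. Let $\mathrm{Alb}$ be its semi-abelian Albanese variety, so that $H_1(C,\bZ)=H_1(\mathrm{Alb},\bZ)$. Fix $m>\dim\mathrm{Alb}$, and let $\sigma:C^m\to\mathrm{Alb}$ be the sum map.

On a dense open subset $O\subset C^m$, the connected components of the fibers of $\sigma$ form a smooth, topologically locally trivial family. Let $T$ be a general member. The image of $\pi_1(T(\bC))$ is normal in $\pi_1(O(\bC))$, which surjects onto $\pi_1(C^m(\bC))$. Hence the geometric \'etale monodromy of $T$ in $H_Z^m$ has as Zariski closure a normal subgroup $N$.

The sum map $C^{m-1}\to\mathrm{Alb}$ is dominant. So at a general point, $d\sigma$ remains surjective when any one coordinate is omitted. It follows that each projection $T\to C$ is dominant, and therefore that $N$ surjects onto each factor $H_Z$. Taking commutators of $N$ with the individual factors, which are perfect, we get $N=H_Z^m$. Thus
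\[
H^0(T_{\bar K},W^{\boxtimes m})=W_0^{\otimes m}.
\]
By (R2), including regularity, every horizontal section of $D(W)^{\boxtimes m}$ on $T(\bC)$ then lies in the trivial connection $D(W_0)^{\boxtimes m}$.

On the other hand, the monodromy character of $L^{\boxtimes m}$ is pulled back along $\sigma$, so it is trivial on $T$. Hence $L^{\boxtimes m}|_T$ has a nonzero horizontal section, and it is contained in $D(W_0)^{\boxtimes m}|_T$. This gives \eqref{E: line} at one point, and therefore everywhere.

\medskip

We prove (iii). Moving $x$ to a nearby general point of $\Lambda$, we may assume that $\Lambda$ is smooth and $x=z$. We lift $\Lambda$ to a germ at $y$. Let $P$ be the Zariski closure of the horizontal leaf through the identity in $\operatorname{Isom}(\mD_y,\mD|_Y)$. By (ii) and regularity, $P$ is a principal $H'$-bundle with Galois group $H'$.

The map $\phi(q)=q^{-1}(F)$ on $P$ is algebraic and equivariant. By (i) and analytic continuation, its image is the orbit $H'F_y$. Its fibers therefore have dimension $\dim Z+\dim H'-\delta(Z)$. So the horizontal lift of $\Lambda$ lies in an irreducible algebraic subvariety $V\subset P$ with
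\[
\dim V\le s+\dim Z+\dim H'-\delta(Z).
\]
Since $\Lambda$ is Zariski dense in $Y$, (R5) gives $\dim V\ge\dim\Lambda+\dim H'$. This is the required inequality. \qed

\section{A Zilber--Pink theorem}\label{S: ZP}

\subsection{Germs through a general point}\label{S: general}
Let $I$ be the set of simple factors of $G$. For $J\subset I$, let $G_J$ be the product of the factors in $J$. We use two facts from \cite[\S\S2--4]{Ko}.

First, if a subvariety $Z$ passes through a very general point, then $H_Z$ is normal in $G$, so that $H_Z=G_J$ for some $J$. Indeed, the normalizations of all subvarieties fit into countably many topologically locally trivial families, and a very general point meets only the dominant ones. In a dominant family, the fundamental group of a member has normal image in that of the total space, and the latter has image of finite index in $\pi_1(X(\bC))$.

Second, the representation in $G/G_J$ has a Shafarevich map. After restriction to a dense open set, it is a smooth, topologically locally trivial morphism
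\[
\pi_J:U_J\to B_J
\]
with connected fibers and with the following properties.
\begin{enumerate}
\item[(a)] The closure $Y$ of any fiber satisfies $H_Y\subset G_J$.
\item[(b)] If $Z$ passes through a very general point and $H_Z\subset G_J$, then $Z\cap U_J$ lies in a fiber.
\end{enumerate}
Put $U=\bigcap_JU_J$. Let $d_J$ be the number of negative weights of $\operatorname{Lie}G_J$ minus the relative dimension of $\pi_J$. Then $d_I=\df(X)$. In (a) we have $\df(Y)\le d_J$, and in (b) we have $d_J\le\df(Z)$ if $H_Z=G_J$.

\begin{prop}\label{P: generic}
Let $t\in\bZ$. Let $E_t$ be the set of points $x\in U(\bC)$ through which there passes a germ of a complex submanifold $\Lambda$ such that:
\begin{enumerate}
\item[(i)] $\Phi_x(\Lambda)\subset HF_x$ for some connected semisimple subgroup $H\subset\GL(\mD_x)$ with $\dim HF_x\le\dim\Lambda+t$;
\item[(ii)] $d\pi_J$ is nonzero on $T_x\Lambda$ for every $J$ with $d_J\le t$.
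\end{enumerate}
Then $E_t$ is not Zariski dense in $X$.
\end{prop}

\begin{proof}
Suppose that it is dense. Let $r$ be the rank of $\mD$. The connected semisimple subgroups of $\GL_r(\bC)$ fall into finitely many conjugacy classes. We may therefore fix one such subgroup $H$ and an integer $e$ so that the points admitting a germ of dimension $e$, with group conjugate to $H$, are still dense.

Let $P\to U$ be the frame bundle of $\mD$, and put $\phi(q)=q^{-1}(F)$. For $n\ge1$ put $R_n=\bC[z_1,\dots,z_e]/(z_1,\dots,z_e)^{n+1}$. Let $\Gamma_n$ be the set of pairs $(q,\gamma)$, where $\gamma\in U(R_n)$ and $q$ is a frame at $\gamma(0)$, satisfying the following conditions.
\begin{itemize}
\item The differential of $\gamma$ at the origin is injective, and that of $\pi_J\gamma$ is nonzero whenever $d_J\le t$.
\item The orbit $H\phi(q)$ has dimension at most $e+t$.
\item If $\tilde\gamma\in P(R_n)$ is the horizontal lift of $\gamma$ through $q$, then $\phi(\tilde\gamma)\in H(R_n)\phi(q)$.
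\end{itemize}
The connection is algebraic, so $\Gamma_n$ is constructible. Its image in $U$ is dense, and hence contains a nonempty open set.

Choose a very general point $x$ lying in all of these images. The fibers of the $\Gamma_n$ over $x$ form an inverse system of nonempty constructible sets, with algebraic transition maps. Since $\bC$ is algebraically closed and uncountable, the inverse limit is nonempty. We obtain a formal immersion $\gamma$ of dimension $e$ at $x$, which $\Phi_x$ sends into an orbit $\mO$ of dimension at most $e+t$. Moreover $\pi_J\gamma$ is non-constant whenever $d_J\le t$.

Let $\Lambda$ be an irreducible component of the analytic germ $\Phi_x^{-1}(\overline{\mO})$ through which $\gamma$ factors. Then $\dim\Lambda\ge e$. Its Zariski closure $Z$ passes through $x$, so $H_Z=G_J$ for some $J$. By Theorem \ref{T: period}(iii),
\[
d_J\le\df(Z)\le\dim\mO-\dim\Lambda\le t .
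\]
Hence $\pi_J\gamma$ is non-constant. But $Z\cap U_J$ lies in a fiber of $\pi_J$ by (b), which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T: ZP}}
We first show that there is a proper closed subset of $X$ containing every optimal subvariety that is not the closure of a fiber of some $\pi_J$.

Let $Z$ be such an optimal subvariety meeting $U$, and put $t=\df(Z)$. Let $J$ satisfy $d_J\le t$. If $\pi_J$ were constant on $Z$, then $Z$ would lie in the closure $Y$ of a fiber, with $\df(Y)\le d_J\le\df(Z)$. Optimality would give $Z=Y$, which we have excluded. So $\pi_J$ is non-constant on $Z$. By Theorem \ref{T: period}(i), a general point of $Z$ then lies in $E_t$. Only finitely many values of $t$ occur, and the assertion follows from Proposition \ref{P: generic}.

Now we show, by induction on the dimension of a subvariety $W$, that the optimal subvarieties of $X$ contained in $W$ have bounded degree. On a connected finite \'etale cover $W'$ of $W^{\sm}$, conjugation gives a homomorphism
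\[
\rho_W:\pi_1(W')\to H_W^{\mathrm{ad}}(\bQ_p)
\]
with Zariski dense geometric image. By \eqref{E: center}, the number $\delta$ of a subvariety of $W'$ is the same for $\rho$ and for $\rho_W$. It is also unchanged on passing to the image in $W$.

Therefore, if $Z\subset W$ is optimal and meets $W^{\sm}$, the components of its preimage in $W'$ are optimal for $\rho_W$. By the first step, applied to $\rho_W$, such a $Z$ either lies in a fixed proper closed subset of $W$, or is the closure of the image of a fiber of one of finitely many morphisms. Subvarieties of the second kind have bounded degree. The induction hypothesis handles those of the first kind and those inside the singular locus of $W$. \qed

\section{Applications}\label{S: app}

\subsection{Local systems of level at least three}

\begin{dfn}
Let $H\subset\Aut(\mD_x)$ be a connected semisimple subgroup with Lie algebra $\fh$. Let $\fq=\fh^\perp$ for the Killing form, so that $\mD_x=\fh\oplus\fq$. An orbit $HF'\subset\Fl_x$ is \emph{deep} if $F'$ is the direct sum of its restrictions to $\fh$ and $\fq$, and $\gr^j_{F'}\fq\ne0$ for some $j\le-2$.
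\end{dfn}

This does not depend on the point $F'$ of the orbit, since $H$ preserves $\fh$ and $\fq$. The next lemma replaces the Lie-theoretic part of \cite{BKU}, and needs no real structure.

\begin{lem}\label{L: deep}
Suppose that $\rho$ has level at least three. If $N\ne G$ in Lemma \ref{L: orbit}, then the orbit $HF_x$ is deep.
\end{lem}

\begin{proof}
We have $\fg=\fh\oplus\fq$ as local systems on $S$, where $\fq=\fh^\perp\ne0$. This gives the splitting of the filtration. From $[\fh,\fq]\subset\fq$ we see that $\fq+[\fq,\fq]$ is stable under $\fh$. It is also stable under $\fq$, because
\[
[\fq,\fg]=[\fq,\fh+\fq]\subset\fq+[\fq,\fq].
\]
So it is a nonzero ideal of $\fg$. If all weights of $\fq$ were at least $-1$, all weights of this ideal would be at least $-2$. By symmetry they would lie in $[-2,2]$, contrary to the hypothesis.
\end{proof}

Griffiths transversality makes some of the equations of a deep orbit redundant. For Hodge classes this observation goes back to \cite{CGGH}.

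\begin{lem}\label{L: excess}
Let $\mO=HF_x$ be a deep orbit. Then every irreducible component $\Lambda$ of the germ $\Phi_x^{-1}(\mO)$ satisfies
\[
\dim\mO-\dim\Lambda<\df(X).
\]
\end{lem}

\begin{proof}
By Theorem \ref{T: period}(i), $\Phi_x$ takes values in the homogeneous space $\mathcal F=H_{X,x}F_x$, of dimension $\delta(X)$. It is tangent to the invariant subbundle $T^h\subset T\mathcal F$ whose fiber at $F_x$ is $F^{-1}\mD_x/F^0\mD_x$.

The codimension of $\mO$ in $\mathcal F$ is $c=\dim\fq/F^0\fq$. By homogeneity under $H$, the image of $T^h$ in the normal bundle of $\mO$ has constant rank $a=\dim\gr^{-1}\fq$. Since $\mO$ is deep, $a<c$.

We can therefore choose local generators $u_1,\dots,u_a,v_1,\dots,v_{c-a}$ of the ideal of $\mO$ such that each $dv_j$ kills $T^h$ along $\mO$. For any local section $\xi$ of $T^h$, the function $\xi(v_j)$ then lies in the ideal $(u,v)$.

Let $\gamma$ be a holomorphic arc centered at $x$ on which $u\circ\Phi_x$ vanishes. The vector $v\circ\Phi_x\circ\gamma$ satisfies a homogeneous linear differential equation with holomorphic coefficients. It vanishes at the origin, so it is zero. By curve selection, $\Phi_x^{-1}(\mO)$ is defined as a set by the $a$ equations $u\circ\Phi_x=0$. Hence $\dim\Lambda\ge\dim X-a$, and
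\[
\dim\mO-\dim\Lambda\le\delta(X)-c-\dim X+a<\df(X).\qedhere
\]
\end{proof}

\begin{lem}\label{L: closure}
Suppose that $\Phi_x$ sends a formal germ centered at $x$ into a deep orbit $\mO$. Then the Zariski closure $Z$ of this germ satisfies $H_Z\ne G$.
\end{lem}

\begin{proof}
The formal germ factors through an irreducible component $\Lambda_0$ of the analytic germ $Z\cap\Phi_x^{-1}(\mO)$. So $\Lambda_0$ is Zariski dense in $Z$. Moving $x$ to a nearby general point of $\Lambda_0$, and transporting $\mO$, we may assume that $\Lambda_0$ and $Z$ are smooth at $x$.

Suppose that $H_Z=G$. Then Lemma \ref{L: excess} applies with $Z^{\sm}$ in place of $X$. It gives an irreducible germ $\Lambda\supset\Lambda_0$ in $Z$, sent into $\mO$, with $\dim\mO-\dim\Lambda<\df(Z)$. Since $\Lambda$ is Zariski dense in $Z$, this contradicts Theorem \ref{T: period}(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: main}(i)]
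We first show that the special subvarieties are not Zariski dense. Let $Z$ be special and $z\in Z^{\sm}\cap U$. By Theorem \ref{T: period}(i) and Lemma \ref{L: deep}, $\Phi_z$ sends the germ of $Z$ into a deep orbit $\mO$. Let $\Lambda$ be an irreducible component of $\Phi_z^{-1}(\mO)$ containing this germ, and put $t=\df(X)-1$. By Lemma \ref{L: excess}, $\dim\mO\le\dim\Lambda+t$.

If $d_J\le t$, then $J\ne I$. Since $Z$ is special, $H_Z\not\subset G_J$. By property (a) in \S\ref{S: general}, $\pi_J$ is non-constant on $Z$, and hence on $\Lambda$. So the general points of $\Lambda$ belong to $E_t$, and $z$ lies in the closure of $E_t$. Proposition \ref{P: generic} now gives the non-density.

Let $W$ be an irreducible component of the Zariski closure of the union of all special subvarieties. The special subvarieties that lie in $W$ and meet $W^{\sm}$ are dense in $W$. If $H_W=G$, this contradicts the first step applied to $W^{\sm}$, on which $\rho$ has the same weights. So $H_W\ne G$. As $H_W$ contains $H_Z$ for some special $Z$, the subvariety $W$ is special. Thus the finitely many components $W$ are the maximal special subvarieties.
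\end{proof}

\begin{proof}[Proof of Theorem \ref{T: main}(ii)]
After passing to a connected finite \'etale cover of $S$ and enlarging $K$, we may assume that $\pi_1(S)$ maps into a proper connected reductive subgroup $M$. Apply Lemmas \ref{L: orbit} and \ref{L: deep} with $A=N=M$. They show that the formal germ of $S$ at a classical point is sent into a deep orbit. Since $S$ is smooth and geometrically connected, the image of this germ has Zariski closure $Z$. We conclude by Lemma \ref{L: closure}.
\end{proof}

\subsection{Isolated points}
To prove Theorem \ref{T: main}(iii) we use Shimizu's theorem \cite{Sh}: a de Rham local system is horizontal semistable \'etale locally around each classical point.

For us this means the following. After enlarging $K$, there is a ball $B$ around $x$ on which $D(\fg)$ is generated by horizontal sections. For each classical $y\in B$ the stalk $\fg_y$ is semistable. Finally, parallel transport $\mD_y\simeq\mD_x$ comes from a Frobenius-equivariant identification of $D_{\st}(\fg_y)$ with a scalar extension of $D_{\st}(\fg_x)$. We make these identifications, and write $\Phi:B\to\Fl_x^{\an}$ for the resulting $p$-adic period map.

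Let $T\subset\Aut(\mD_x)$ be the maximal torus given by Frobenius at $x$. It does not change when Frobenius is replaced by a power.

Let $y\in B$ be exceptional, with proper connected reductive group $M$ and Lie algebra $\fm$. The automorphism group $M'$ of the fiber functor $\omega_y$ on $\Rep(M)$ is the connected reductive subgroup of $\Aut(\mD_x)$ with Lie algebra $D(\fm)_y$. A power of Frobenius is a linear tensor automorphism of this functor. Hence $T\subset M'$. The Lie algebra of $M'$ is then spanned by $\operatorname{Lie}T$ and some root spaces, so there are only finitely many possibilities for $M'$.

The filtration $\Phi(y)$ comes from an exact tensor filtration of $\omega_y$, and is therefore split by a cocharacter of $M'$. There are only finitely many conjugacy classes of cocharacters of $M'$ with the prescribed weights on $\mD_x$. Consequently, as $y$ runs through the exceptional points of $B$, only finitely many orbits
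\[
\mO=M'\Phi(y)=(M')^{\mathrm{der}}\Phi(y)
\]
occur. Each of them is closed, because the stabilizer is parabolic, and deep, by Lemma \ref{L: deep}. We may assume that they are all defined over $K$.

Each $\Phi^{-1}(\mO)$ is a closed analytic subset of $B$. Suppose that one of them has positive dimension at $x$. Then it contains a non-constant formal arc centered at $x$. By Lemma \ref{L: closure}, the Zariski closure of this arc is a positive-dimensional subvariety $Z$ through $x$ with $H_Z\ne G$. This is excluded by hypothesis. After shrinking $B$, all the sets $\Phi^{-1}(\mO)$ are thus contained in $\{x\}$. \qed

\subsection{Number fields and hypersurfaces}

\begin{proof}[Proof of Theorem \ref{T: global}]
Let $k$ be the number field and $K$ its completion at the given place, and embed $\bar k$ in $\bar K$. In characteristic zero, geometric fundamental groups do not change under extension of algebraically closed fields. So a subvariety over $\bar k$ is special if and only if its base change to $\bar K$ is. For the same reason, $\Aut(\bar K/\bar k)$ permutes the special subvarieties of $X_{\bar K}$. By Theorem \ref{T: main}(i), the maximal ones have finite orbits under this group. They are therefore defined over $\bar k$.
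\end{proof}

\begin{proof}[Proof of Theorem \ref{T: hyp}]
Let $\bV$ be the primitive cohomology of the universal hypersurface. Its connected geometric monodromy group is the full symplectic group for $n$ odd, and the full special orthogonal group for $n$ even \cite{Be}. Thus $G$ is absolutely simple, and $\fg$ is $(\operatorname{Sym}^2\bV)(n)$ or $(\wedge^2\bV)(n)$ respectively.

Since $d\ge n+2$, both $h^{n,0}$ and $h^{n-1,1}$ are nonzero. So $\fg$ has the weight $n$ in the first case and the weight $n-1$ in the second. In both cases the level is at least three.

Let $\Sigma$ be the union of the special subvarieties of $U_{n,d}$. It is a proper closed subset, by Theorem \ref{T: global} applied to a finite \'etale cover, and by the proof of that theorem it contains every special subvariety over $\bar K$. It is Galois stable. It is independent of $p$, because the groups $H_Z$ can be computed from Betti cohomology.

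Let $f$ be as in the theorem. We may assume that $S$ is geometrically connected. Let $Z$ be the Zariski closure of $f(S)$. The stabilizer of a nontrivial orthogonal decomposition of $\bV$ has as identity component a proper reductive subgroup. So $f$ is exceptional, and $H_Z\ne G$ by Theorem \ref{T: main}(ii).

If $H_Z$ were trivial, the period map would be constant on $Z$ by Theorem \ref{T: period}(i). By Griffiths' infinitesimal Torelli theorem for hypersurfaces, the moduli would then be constant on $Z$, contrary to the assumption. Hence $Z$ is special, and $f(S)\subset\Sigma$.
\end{proof}

\end{document}
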